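\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Fpb}{\overline{\mathbb{F}}_p}
\newcommand{\Xb}{\overline{X}}
\DeclareMathOperator{\pole}{pole}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Pic}{Pic}

\title{Holonomic $D$-modules and Gieseker's conjecture for open varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

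\begin{document}

\begin{abstract}
Let $X$ be a smooth quasi-projective variety over a field $\kk$ of characteristic $p$. We compare $\OO_X$-coherent $D_X$-modules with finite \'etale covers of $X$, allowing wild ramification. If $\kk$ is finite and $X$ has no nonconstant functions, we show that such a module is holonomic exactly when it has finite monodromy. Over an arbitrary algebraically closed field, we prove Gieseker's conjecture for every $X$ whose vector bundles have finite dimensional spaces of sections. This includes the smooth loci of normal projective varieties, a case previously known over $\Fpb$. Over $\Fpb$ we prove it for every $X$ and all modules of linear growth.
\end{abstract}

\maketitle

\section{Introduction}

Let $\kk$ be a perfect field of characteristic $p>0$, and let $D$ be the ring of differential operators on $R=\kk[x_1,\dots,x_n]$. Zhang \cite[Theorem 1.2]{Zhang} showed that restriction of scalars along a Keller map, that is, an \'etale endomorphism of $R$, preserves the holonomic $D$-modules of Bavula and Lyubeznik (\cite{Bavula, Lyubeznik}). His proof rests on an estimate: the coefficients of the lift of $\partial_i^{[b]}$ have degree at most linear in $b$. So \'etale maps produce $D$-modules that are holonomic and grow linearly. In this article we study the converse: to what extent are such $D$-modules governed by \'etale maps?

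By a \emph{variety} we mean a smooth, geometrically connected, quasi-projective $\kk$-scheme $X$ of positive dimension. An $\OO_X$-coherent $D_X$-module is called a \emph{stratified bundle}. It has \emph{finite monodromy} if it becomes trivial on a finite \'etale cover. Gieseker \cite{Gieseker} conjectured that, over an algebraically closed field, a projective variety with trivial \'etale fundamental group has only trivial stratified bundles. This was proved by Esnault and Mehta \cite{EM}, and was recently extended to normal proper schemes by Langer and L.~Zhang \cite{LZ}. Esnault asked whether properness is needed (see Question i) in \cite[\S1]{ES}). The closest earlier result is due to Esnault and Srinivas \cite{ES}: the conjecture holds if $X$ has a normal projective compactification with boundary of codimension at least two and, in addition, $\kk=\Fpb$. They use the first hypothesis to obtain boundedness. They impose the second because a surjective specialization map for fundamental groups of open varieties is not available.

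We call a stratified bundle \emph{holonomic} if restriction of scalars along some \'etale chart $U\to\Aff^n$ makes it a holonomic $D$-module (Definition \ref{defn: holonomic}). In \S\ref{sec: finite} we determine these bundles over a finite field.

\begin{theorem}[=Theorem \ref{thm: finite field}]
\label{main 1}
Let $X$ be a variety over a finite field $\kk$.
\begin{enumerate}
\item If $H^0(X,\OO_X)=\kk$, then a stratified bundle on $X$ is holonomic if and only if it has finite monodromy.
\item $X_{\bar\kk}$ is simply connected if and only if every holonomic stratified bundle on $X$ is trivial.
\end{enumerate}
\end{theorem}

Part (2) has no counterpart in characteristic 0, where $e^x$ defines a nontrivial holonomic module on the simply connected variety $\Aff^1$. The hypothesis in (1) cannot be weakened: the conclusion fails on every variety with a nonconstant function (Example \ref{ex: infinite}).

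Over an algebraically closed field, infinite monodromy occurs already on elliptic curves, and other methods are needed. Following \cite{BV}, call $X$ \emph{pseudo-proper} if $H^0(X,V)$ is finite dimensional for every vector bundle $V$. In \S\ref{sec: pseudo} we prove Gieseker's conjecture for these varieties, with no condition on the field or on the bundle.

\begin{theorem}[=Theorem \ref{thm: pseudo}]
\label{main 2}
Let $\kk$ be any algebraically closed field of characteristic $p$. Let $f:Y\to X$ be a morphism of pseudo-proper varieties that induces the trivial homomorphism on \'etale fundamental groups. Then $f^*E$ is trivial for every stratified bundle $E$ on $X$. In particular, every stratified bundle on a simply connected pseudo-proper variety is trivial.
\end{theorem}

The smooth locus of a normal projective scheme is pseudo-proper. Hence Theorem \ref{main 2} removes the hypothesis $\kk=\Fpb$ from \cite{ES}, and it also weakens the hypothesis on the boundary (Remark \ref{rmk: examples}). For projective $X$ and $Y$ it is the main theorem of \cite{ES2}.

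In \S\ref{sec: linear} we drop all conditions on the boundary and impose an estimate of Zhang's type instead. A stratified bundle has \emph{linear growth} if operators of order $j$ create poles of order $O(j)$ along the boundary (Definition \ref{defn: linear}).

\begin{theorem}[=Theorem \ref{thm: linear}]
\label{main 3}
A variety over $\Fpb$ is simply connected if and only if every stratified bundle of linear growth on it is trivial.
\end{theorem}

We do not prove Theorem \ref{main 1}(2) or Theorem \ref{main 3} over larger fields, and we make no claim about arbitrary stratified bundles on varieties that are not pseudo-proper.

The proof of Theorem \ref{main 1} attaches a finite automaton to a holonomic bundle and applies a pumping argument. The use of Cartier operators for this purpose goes back to Christol \cite{Christol}, and B\"ogvad \cite{Bogvad} used the same Frobenius decompositions to define an analogue of holonomic modules. For Theorems \ref{main 2} and \ref{main 3} we follow the strategy of \cite{EM}, which obtains covers from periodic points supplied by Hrushovski's theorem. We add two ingredients. An elementary construction (Lemma \ref{generation}) replaces the boundedness theorems and moduli spaces of stable sheaves. And since Frobenius pull-back has zero differential, we can lift periodic points to $\kk$ without specializing fundamental groups.

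\section{Stratified bundles and holonomicity}
\label{sec: prelim}

Let $X$ be a variety of dimension $n$ with function field $K$, and let $F$ be the absolute Frobenius. Fix a normal projective compactification $\Xb$. The letter $\Gamma$ denotes a prime divisor of $\Xb$, with local ring $\OO_\Gamma$ and valuation $v_\Gamma$. We call $\Gamma$ \emph{interior} if it meets $X$, and a \emph{boundary} divisor otherwise. Set $\pole_\Gamma(g)=\max\{0,-v_\Gamma(g)\}$ for $g\in K$; for a matrix, take the maximum over the entries. For an effective divisor $\Delta$ set $P(\Delta)=H^0(\Xb,\OO(\Delta))$, a finite dimensional subspace of $K$. We write $B^{[q]}$ for the entrywise $q$-th power of a matrix $B$.

\begin{remark}[Katz's theorem]
By \cite[Theorem 1.3]{Gieseker}, a stratified bundle is the same as a sequence of vector bundles $E=E_0,E_1,\dots$ with isomorphisms $F^*E_{e+1}\cong E_e$. We write $s\mapsto s^p$ for the resulting $p$-linear map $E_{e+1}\to E_e$. If an operator $\theta$ is linear over $p^e$-th powers, then
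\begin{equation}
\label{action}
\theta(g\,s^{p^e})=\theta(g)\,s^{p^e}\qquad (g\in\OO_X,\ s\in E_e).
\end{equation}
Operators of order $<p^e$ are linear over $p^e$-th powers, and operators that are linear over $p^e$-th powers have order $<np^e$. We write $E_{e,K}$ and $E_{e,\Gamma}$ for the stalks at the generic points of $X$ and of an interior $\Gamma$.

If $h:Y\to X$ is a connected finite \'etale cover, then $h_*\OO_Y$ is a stratified bundle with $E_e=h_*\OO_Y$ for all $e$. Its horizontal sections form the field of constants of $Y$.
\end{remark}

\begin{remark}[Periodic bundles]
\label{LS}
A vector bundle $V$ is \emph{periodic} if there is an isomorphism $F^{l*}V\cong V$ with $l\geq1$. In that case, on some connected finite \'etale cover, $V$ has a basis fixed by this isomorphism (\cite{LS}, \cite[Proposition 4.1.1]{Katz}). Over a field this is Lang's theorem.
\end{remark}

\begin{lemma}
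\label{trivial}
\begin{enumerate}
\item Let $E$ be a stratified bundle on a smooth $\kk$-scheme $Y$ such that $H^0(Y,\OO_Y)$ is a perfect field. If infinitely many $E_e$ are trivial vector bundles, then $E$ is trivial.
\item If $\kk=\bar\kk$ and $X$ is simply connected, then $H^0(X,\OO_X)=\kk$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) All $E_e$ are trivial, so the maps $H^0(E_{e+1})\to H^0(E_e)$ are bijective. By \eqref{action} every global section of $E$ is horizontal.

(2) Otherwise some regular function has a pole along some $\Gamma$. Choose a regular function $g$ with $\pole_\Gamma(g)$ positive and minimal. The cover $y^p-y=g$ splits, and a solution $y$ has a pole of smaller positive order.
\end{proof}

By \emph{coordinates} we mean a separating transcendence basis $x=(x_1,\dots,x_n)$ of $K/\kk$. They are \emph{\'etale at $\Gamma$} if they define an \'etale map near the generic point of $\Gamma$. Then the monomials $x^a$ with $0\leq a_i<p^j$ form a basis of $\OO_\Gamma$ over $\OO_\Gamma^{p^j}$. Given coordinates are \'etale at all but finitely many $\Gamma$, and every $\Gamma$ admits \'etale coordinates. Each $s\in E_{e,K}$ has a unique expansion
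\[s=\sum_{0\leq a_1,\dots,a_n<p^j}x^a\rho_{j,a}(s)^{p^j},\qquad \rho_{j,a}(s)\in E_{e+j,K}.\]
We call the $\rho_{j,a}(s)$ the \emph{components of $s$ at depth $j$} and denote their $\kk$-span by $A_j(s)$. The \emph{width} of $s$ is $\sup_j\dim_\kk A_j(s)$. Components of components are again components, and the depths add. All this applies to elements of $K$, by taking $E=\OO_X$.

The contraction in the next lemma is a familiar feature of Cartier operators ({\it cf.} \cite{Anderson}).

\begin{lemma}
\label{contraction}
Let $x$ be coordinates. There is an effective divisor $\Delta_x$, supported on the $\Gamma$ at which $x$ is not \'etale, with the following properties.
\begin{enumerate}
\item For all $g\in K$ and all $\Gamma$, $j$, $a$,
\[\pole_\Gamma(\rho_{j,a}(g))\leq\lceil\pole_\Gamma(g)/p^j\rceil+\mult_\Gamma\Delta_x.\]
For interior $\Gamma$, the same holds for rational sections of the bundles $E_e$.
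\item If $\Delta\geq\Delta_x$ and $c\geq4$, then the components at depth one of the elements of $P((c+1)\Delta)$ lie in $P(\max\{4,c-1\}\Delta)$.
\end{enumerate}
Moreover, if $x$ is \'etale at an interior $\Gamma$, then the components at depth $e$ of a basis of $E_\Gamma$ generate $E_{e,\Gamma}$.
\end{lemma}
\begin{proof}
We have $\rho_{1,a}(h^pg)=h\rho_{1,a}(g)$, and $\OO_\Gamma$ is finite over $\OO_\Gamma^p$. So $\pole_\Gamma(\rho_{1,a}(g))\leq\lceil\pole_\Gamma(g)/p\rceil+c_\Gamma$ for an integer $c_\Gamma$, which can be taken to be $0$ where $x$ is \'etale. Induction on $j$ gives (1) with $\Delta_x=\sum2c_\Gamma\Gamma$. For sections, use a basis of $E_{e+j,\Gamma}$. Part (2) follows from $\lceil(c+1)/2\rceil+1\leq\max\{4,c-1\}$. In the last statement, the components generate a submodule of $E_{e,\Gamma}$ whose pull-back by $F^e$ is $E_\Gamma$, and $F$ is faithfully flat.
\end{proof}

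Let $\mathscr{F}_i\subset D$ be the span of the operators $x^a\partial^{[b]}$ with $|a|+|b|\leq i$. A $D$-module $M$ is \emph{holonomic} (\cite[Definition 3.4]{Lyubeznik}) if it is an increasing union of subspaces $M_i$ with $\mathscr{F}_jM_i\subseteq M_{i+j}$ and $\dim_\kk M_i=O(i^n)$. This property passes to submodules and finite direct sums.

\begin{definition}
\label{defn: holonomic}
A \emph{chart} is a nonempty affine open $U\subseteq X$ with an \'etale map $x:U\to\Aff^n$. Differential operators on $R$ extend uniquely to $U$, so $E(U)$ is a $D$-module for each stratified bundle $E$. We say that $E$ is \emph{holonomic} if this $D$-module is holonomic for some chart.
\end{definition}

\begin{lemma}
\label{width}
If $E(U)$ is holonomic for the chart $(U,x)$, then every $z\in E(U)$ has finite width.
\end{lemma}
\begin{proof}
Put $q=p^e$. The operator $g\mapsto\rho_{e,a}(g)^q$ on $R$ has order $<nq$ and is homogeneous of degree $-|a|$, so it lies in $\mathscr{F}_{2nq}$. Its extension to $U$ is given by the same formula, and by \eqref{action} it sends $z$ to $\rho_{e,a}(z)^q$. Let $s$ run through a basis of $A_e(z)$ and let $0\leq b_i<q$. The elements $x^bs^q$ are linearly independent over $\kk$ and lie in $\mathscr{F}_{3nq}z$. Hence $q^n\dim_\kk A_e(z)=O(q^n)$.
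\end{proof}

\begin{lemma}
\label{sufficient}
Let $(U,x)$ be a chart. Assume that each $E_e(U)$ is generated by a column $z_e$ of $N$ sections, that $z_e=B_ez_{e+1}^p$, and that the entries of all the matrices $B_e$ lie in one finite dimensional subspace of $\OO(U)$. Then $E(U)$ is holonomic. In particular, stratified bundles with finite monodromy are holonomic on every chart.
\end{lemma}
\begin{proof}
Choose $\Delta\geq\Delta_x$, with support the union of the $\Gamma$ that miss $U$, such that $P(\Delta)$ contains the entries of the $B_e$. Let $V_e$ be the space of combinations of the entries of $z_e$ with coefficients in $P(4\Delta)$. By Lemma \ref{contraction}(2), the components of $V_e$ at depth one lie in $V_{e+1}$. Also, the components at depth $e$ of any given element of $E(U)$ lie in $V_e$ for $e\gg0$. Therefore
\[R_{\leq i+np^e}V_e^{p^e}\subseteq R_{\leq i+np^{e+1}}V_{e+1}^{p^{e+1}},\]
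where $R_{\leq d}$ denotes the polynomials of degree at most $d$. Let $M_i$ be the left-hand side for the least $e$ with $p^e>i$. These subspaces exhaust $E(U)$ and have dimension $O(i^n)$, and \eqref{action} gives $\mathscr{F}_jM_i\subseteq M_{i+j}$.

For $E=h_*\OO_Y$ we may take $z_e$ and $B_e$ independent of $e$. If $h^*E$ is trivial of rank $r$, then $E$ embeds in $(h_*\OO_Y)^r$.
\end{proof}

\section{Holonomic bundles over finite fields}
\label{sec: finite}

A line bundle on a variety without nonconstant functions can have an infinite dimensional space of sections (Remark \ref{rmk: examples}). The next result shows that few of these sections have small width.

\begin{proposition}
\label{pumping}
Assume that $\kk$ is finite and $H^0(X,\OO_X)=\kk$. Fix coordinates $x$, an integer $N$ and an effective divisor $\Delta$. Only finitely many $g\in K$ have width at most $N$ and satisfy $\pole_\Gamma(g)\leq\mult_\Gamma\Delta$ for all interior $\Gamma$.
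\end{proposition}
\begin{proof}
Enlarge $\Delta$ so that its support contains the boundary divisors and the poles of the $x_i$. Set $\Delta'=\Delta+\Delta_x$. By Lemma \ref{contraction}(1), $\Delta'$ bounds the interior poles of all components of any $g$ as in the statement.

Let $\mathcal{S}$ be the finite set of interior divisors in the support of $\Delta'$. For $\Gamma\in\mathcal{S}$ choose coordinates \'etale at $\Gamma$, and write $\rho^\Gamma_a$ for the components at depth one in these coordinates. Choose $\gamma\in K^\times$ with $v_\Gamma(\gamma)\geq\mult_\Gamma\Delta'$ for all $\Gamma\in\mathcal{S}$. By Lemma \ref{contraction}(2) there is a finite dimensional subspace $P\subset K$ containing $\gamma$ such that
\[\rho^\Gamma_a(x^bP)\subseteq P\qquad(\Gamma\in\mathcal{S},\ 0\leq a_i,b_i<p).\]
Define the \emph{type} of a column $w\in K^d$ to be the integer $d$ together with the set of pairs $(\Gamma,c)$ such that $\Gamma\in\mathcal{S}$, $c\in P^d$ is a row, and $cw\in\OO_\Gamma$. As $\kk$ is finite, the number $J$ of types with $d\leq N$ is finite.

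Now let $g\neq 0$ be as in the statement. Let $y_j$ be a column whose entries form a basis of $A_j(g)$. Then $y_j=B_jy_{j+1}^{[p]}$, where the entries of $B_j$ are polynomials in $x$ of degree $<p$ in each variable. For any column $w$ and any row $c$ over $P$,
\[cB_jw^{[p]}\in\OO_\Gamma\iff\rho^\Gamma_a(cB_j)\,w\in\OO_\Gamma\ \text{ for all }a,\]
and $\rho^\Gamma_a(cB_j)$ is again a row over $P$. So the type of $B_jw^{[p]}$ depends only on $B_j$ and the type of $w$.

Choose $j<j'\leq J$ such that $y_j$ and $y_{j'}$ have the same type. Put $q=p^{j'-j}$, and let $\tau:K^d\to K^d$, $\tau(w)=Bw^{[q]}$, be the composite of the maps $w\mapsto B_iw^{[p]}$ for $j\leq i<j'$. Since $\tau(y_{j'})=y_j$, all the columns $w_i=\tau^i(y_{j'})$ have the same type. In particular $\gamma w_i$ has entries in $\OO_\Gamma$ for $\Gamma\in\mathcal{S}$. Along the other interior divisors, $y_{j'}$ and $B$ have no poles. Hence
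\begin{equation}
\label{bounded orbit}
\sup_i\,\pole_\Gamma(w_i)<\infty\quad\text{for every interior }\Gamma.
\end{equation}

{\it Claim.} The set $\{w_i\mid i\geq0\}$ is finite.

The $K$-span of $\{w_l\mid l\geq i\}$ decreases with $i$. Fix $i$ at which it has reached its final value $\mathcal{M}$. Then $\tau(\mathcal{M})$ spans $\mathcal{M}$. By Lang's theorem, over a finite extension $K'$ of $K$ the space $\mathcal{M}$ has a basis $(\epsilon_\nu)$ fixed by $\tau$. Write $w_i=\sum\lambda_\nu\epsilon_\nu$, so that $w_{i+l}=\sum\lambda_\nu^{q^l}\epsilon_\nu$. By \eqref{bounded orbit}, $\lambda_\nu$ has no pole at any valuation of $K'$ above an interior divisor. Its minimal polynomial over $K$ therefore has coefficients in $H^0(X,\OO_X)=\kk$. So each $\lambda_\nu$ lies in a finite field, which proves the Claim.

Write $B=\sum_bx^bC_b^{[q]}$ with $0\leq b_i<q$ and $C_b\in\Mat_d(\kk)$. The components of $\tau(w)$ at depth $j'-j$ are the columns $C_bw$. The entries of the $C_by_{j'}$ span $A_{j'}(g)$, so the rows of the matrices $C_b$ span $\kk^d$. Hence, for every $w$, the entries of $w$ are $\kk$-linear combinations of the components of the entries of $\tau(w)$. In particular $\tau$ is injective, and the Claim shows that $y_{j'}$ is periodic under $\tau$.

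It follows that the entries of $y_{j'}$ are combinations of their own components at arbitrarily large depth. Their poles lie in the support of $\Delta'$, so Lemma \ref{contraction}(1) gives $A_{j'}(g)\subseteq P(\Delta'+\Delta_x)$. This space is finite, $j'\leq J$, and $g$ is determined by its components at depth $j'$. So there are finitely many possible $g$.
\end{proof}

\begin{theorem}
\label{thm: finite field}
Let $X$ be a variety over a finite field $\kk$.
\begin{enumerate}
\item If $H^0(X,\OO_X)=\kk$, then a stratified bundle on $X$ is holonomic if and only if it has finite monodromy.
\item $X_{\bar\kk}$ is simply connected if and only if every holonomic stratified bundle on $X$ is trivial.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) One implication is Lemma \ref{sufficient}. Let $E$ have rank $r$ and be holonomic on the chart $(U,x)$. We will show that the $E_e$ fall into finitely many isomorphism classes. Choose a basis $z_1,\dots,z_r\in E(U)$ of $E_K$ and set $A_e=\sum_iA_e(z_i)$. The space $A_e$ spans $E_{e,K}$ over $K$. By Lemma \ref{width}, its dimension over $\kk$ is at most some $N$ independent of $e$.

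The group $\Pic(X)$ is finitely generated, as $X$ is regular and of finite type over $\mathbb{Z}$ (\cite{Kahn}). Each $\det E_e$ is infinitely $p$-divisible, hence torsion. By Lemma \ref{trivial}(1) there is $m\geq1$ such that $(\det E)^{\otimes m}$ is a trivial stratified bundle. We identify $(\det E_e)^{\otimes m}$ with $\OO_X$ accordingly. Let $V_e\subset K$ be the $\kk$-span of the elements
\[(s_1\wedge\dots\wedge s_r)\otimes\dots\otimes(s_{rm-r+1}\wedge\dots\wedge s_{rm}),\qquad s_i\in A_e.\]
Expanding each $s_i$ at depth $j$, we find that the components of $V_e$ at depth $j$ lie in $\sum_bx^bV_{e+j}$, where $0\leq b_i<rm$. So the elements of $V_e$ have width at most $(rm)^nN^{rm}$. By Lemma \ref{contraction}(1), their interior poles are bounded by a divisor independent of $e$. Proposition \ref{pumping} shows that $\mathcal{V}=\bigcup_eV_e$ is a finite set.

Identify $E_{e,K}$ with $K^r$ by means of a basis chosen inside $A_e$. By Cramer's rule, the coordinates of each element of $A_e$ are quotients of elements of $\mathcal{V}$. Thus only finitely many subsets of $K^r$ occur as $A_e$.

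A vector bundle on $X$ with generic stalk $K^r$ is determined by its stalks at the interior divisors. If $x$ is \'etale at $\Gamma$ and the $z_i$ form a basis of $E_\Gamma$, then $E_{e,\Gamma}=\OO_\Gamma A_e$ by Lemma \ref{contraction}. Let $\Gamma$ be one of the finitely many other interior divisors. Choose coordinates $t$ \'etale at $\Gamma$, and a basis $\big(\sum_ic_{li}z_i\big)_l$ of $E_\Gamma$. Then $E_{e,\Gamma}$ is generated by the components of this basis with respect to $t$, which are
\[\sum_{i,a}\rho^t_{e,b}(c_{li}x^a)\,\rho_{e,a}(z_i).\]
The elements $c_{li}x^a$ lie in $P(p^e\Delta)$ for some $\Delta$ independent of $e$. So these generators lie in the $\kk$-span of $P(\Delta+\Delta_t)A_e$, which is a finite set. This leaves finitely many possibilities for $E_{e,\Gamma}$, and hence for $E_e$.

Some vector bundle $V$ is therefore isomorphic to $E_e$ for infinitely many $e$. It is periodic, so it becomes trivial on a connected finite \'etale cover $Y$. The ring $H^0(Y,\OO_Y)$ is integral over $\kk$, so it is a finite field. By Lemma \ref{trivial}(1), $E$ becomes trivial on $Y$.

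(2) Let $X_{\bar\kk}$ be simply connected and $E$ holonomic. By Lemma \ref{trivial}(2) and part (1), $E_{\bar\kk}$ is trivial. Horizontal sections commute with extension of the ground field, so $E$ is trivial. Conversely, a connected cover of $X_{\bar\kk}$ of degree $>1$ descends to a cover $Y\to X_{\kk'}$ with $\kk'$ finite. The direct image of $\OO_Y$ on $X$ is holonomic by Lemma \ref{sufficient}. It is nontrivial, because its space of horizontal sections has dimension $[\kk':\kk]$, which is less than its rank.
\end{proof}

\section{Bounded families and periodic points}
\label{sec: families}

In \S\S\ref{sec: families}--\ref{sec: linear} the field $\kk$ is algebraically closed.

\subsection{Presentations by matrices.} Let $X'$ be the smooth locus of $\Xb$. It contains $X$ and meets every $\Gamma$. Let $\OO(1)$ be very ample on $\Xb$.

\begin{lemma}
\label{generation}
Let $L=\OO(c)$ with $c\gg0$.
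\begin{enumerate}
\item For every $e$, the bundle $F^e_*L$ on $X'$ is a subbundle of a finite direct sum of copies of $L$.
\item Let $E$ be a stratified bundle such that $E\otimes L$ is generated by a set of global sections $s$. View each $s$ as a section of $E_e\otimes F^e_*L$. Then $E_e\otimes L$ is generated by the sections $(1\otimes\phi)(s)$, where $\phi$ runs through the $\OO_{X'}$-linear maps $F^e_*L\to L$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Write $c=pc'+i$ with $0\leq i<p$. The bundle $(F_*L)^\vee\otimes L=(F_*\OO(i))^\vee\otimes\OO(c-c')$ is globally generated for $c\gg0$. This is the case $e=1$. As $F$ is finite and flat on $X'$, the functor $F_*$ takes subbundles to subbundles, and the general case follows by induction.

(2) Let $E'\subseteq E_e$ be the subsheaf such that these sections generate $E'\otimes L$. By (1), each $s$ maps to zero in $(E_e/E')\otimes F^e_*L=F^e_*(F^{e*}(E_e/E')\otimes L)$. Hence $F^{e*}(E_e/E')=0$, and $E'=E_e$.
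\end{proof}

Fix a stratified bundle $E$ of rank $r$ and set $N=r+n$. Choose $L$ as in the lemma such that $E\otimes L$ and $E^\vee\otimes L$ are globally generated, and fix finite sets of generators. If a finite dimensional space of sections generates a bundle of rank $r$, then so do $N$ general members, since at each point failure occurs in codimension $n+1$. So we may choose generators $s_{e,1},\dots,s_{e,N}$ of $E_e\otimes L$ and $t_{e,1},\dots,t_{e,N}$ of $E_e^\vee\otimes L$ that are $\kk$-linear combinations of the sections in Lemma \ref{generation}(2). Set
\begin{equation}
\label{Ge}
G_e=\big(\langle t_{e,i},s_{e,j}\rangle\big)\in\Mat_N(H^0(X,L^2)).
\end{equation}

If a matrix $G\in\Mat_N(H^0(X,L^2))$ has rank $r$ at every point of $X$, then the image of $G:(L^{-1})^{\oplus N}\to L^{\oplus N}$ is a vector bundle $\EE_G$. We have $\EE_{G_e}\cong E_e$. The bundle $\EE_G$ is trivial if and only if $G=ba$ for matrices $b$ and $a$ of sizes $N\times r$ and $r\times N$ with entries in $H^0(X,L)$.

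\begin{lemma}
\label{block}
Let $G$ and $G'$ have rank $r$ everywhere, and let $q=p^m$ with $m\geq0$. Then $F^{m*}\EE_G\cong\EE_{G'}$ if and only if there are $u,v\in\Mat_N(H^0(X,L^{q+1}))$ such that all minors of size $r+1$ of the following matrix vanish:
\begin{equation}
\label{block matrix}
\begin{pmatrix}G'&u\\ v&G^{[q]}\end{pmatrix}.
\end{equation}
\end{lemma}
\begin{proof}
The bundle $F^{m*}\EE_G$ is the image of $G^{[q]}$. If both bundles are isomorphic to $V$, take the composite $(L^{-1})^{\oplus N}\oplus(L^{-q})^{\oplus N}\to V\to L^{\oplus N}\oplus(L^q)^{\oplus N}$. Conversely, if the minors vanish, then the image of \eqref{block matrix} is a bundle $V$ of rank $r$. Both diagonal blocks factor through $V$ and have rank $r$ everywhere, so their images are isomorphic to $V$.
\end{proof}

For a finite dimensional subspace $W\subseteq H^0(X,L^2)$, let $S\subseteq\Mat_N(W)$ be the set of matrices that have rank $r$ everywhere. For a finite dimensional subspace $W'\subseteq H^0(X,L^{q+1})$, let $I_m\subseteq S\times S$ be the set of pairs $(G,G')$ for which $u$ and $v$ as in Lemma \ref{block} can be found in $\Mat_N(W')$. The map $G\mapsto G^{[q]}$ is polynomial in the coordinates of $G$. By Chevalley's theorem, $S$ and $I_m$ are constructible.

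\subsection{Periodic points.} We first extract a correspondence from the sequence $(G_e)$.

\begin{lemma}
\label{recurrence}
Let $(G_e)_{e\geq0}$ be any sequence of $\kk$-points of an affine space. There are an irreducible closed subset $T$, an integer $m\geq1$ and an irreducible closed subset $C\subseteq T\times T$ with the following properties. Both projections $C\to T$ are dominant, and every nonempty open subset of $C$ contains $(G_{e+m},G_e)$ for infinitely many $e$.
\end{lemma}
\begin{proof}
Call a set of nonnegative integers \emph{large} if it has positive upper density. If a finite union of sets is large, then so is one of them. Let $T$ be a minimal closed set for which $Q=\{e\mid G_e\in T\}$ is large. Then $T$ is irreducible.

Let $\delta$ be the upper density of $Q$, and let $j>1/\delta$. Among $j$ translates of $Q$, two must have a large intersection. Hence $Q\cap(Q-m)$ is large for some $m\geq1$. Let $C\subseteq T\times T$ be a minimal closed set for which $\{e\mid(G_{e+m},G_e)\in C\}$ is large. By minimality, $C$ is irreducible, and each nonempty open subset of $C$ contains these pairs for a large set of $e$. The closure of either projection of $C$ contains $G_e$ for a large set of $e$, so it equals $T$.
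\end{proof}

\begin{remark}[Hrushovski's theorem]
\label{Hrushovski}
We use this theorem in the form \cite[Theorem 0.1]{Varshavsky}. Let $C$ and $T$ be irreducible schemes of finite type over $\Fpb$, with $T$ defined over a finite field, and let $c_1,c_2:C\to T$ be dominant. For every sufficiently high power $\sigma$ of the geometric Frobenius of $T$ over that field, there is $y\in C(\Fpb)$ with $c_2(y)=\sigma(c_1(y))$.
\end{remark}

Over a larger field a dominant self-map may have no periodic points; an example is multiplication by a transcendental element on $\mathbb{G}_m$. Fakhruddin \cite{Fakhruddin} lifted periodic points from finite fields with the help of a polarization. We use the vanishing of the differential instead.

\begin{lemma}
\label{periodic}
Let $Z$ be an integral $\kk$-scheme of finite type. Let $\psi:Z\dashrightarrow Z$ be a dominant rational map over $\kk$ with $\psi^*\kk(Z)\subseteq\kk(Z)^p$. Then every nonempty open set $U$ on which $\psi$ is defined contains a periodic orbit of $\kk$-points.
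\end{lemma}
\begin{proof}
After shrinking, $Z$ and $U$ are smooth and affine, and $\psi:U\to Z$ has zero differential. Spread out to $\psi:\mathcal{U}\to\mathcal{Z}$ over a finitely generated $\mathbb{F}_p$-subalgebra $A\subseteq\kk$. We may assume that $\mathcal{Z}$ is smooth over $A$ with geometrically irreducible fibers, that $\mathcal{U}$ is open in $\mathcal{Z}$, that $\psi$ is dominant on each fiber, and that its differential relative to $A$ is zero.

Apply Remark \ref{Hrushovski} to a closed fiber. We obtain an $\Fpb$-point $y$ of $\mathcal{U}$ with $\psi(y)=\sigma(y)$. On this fiber $\sigma$ preserves $\mathcal{U}$ and commutes with $\psi$. So $\psi^i(y)=\sigma^i(y)$ for all $i$, and $y$ has some period $l$.

Let $\mathcal{P}$ be the fixed scheme of $\psi^l$ inside the open subset of $\mathcal{U}$ where $\psi^l$ is defined. In \'etale coordinates $t_i$ on $\mathcal{Z}$, it is locally defined by the functions $t_i-\psi^{l*}t_i$, whose differentials are the $dt_i$. So $\mathcal{P}$ is \'etale over $A$. Being nonempty, it meets the generic fiber, and hence it has a point over $A\subseteq\kk$.
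\end{proof}

\section{Pseudo-proper varieties}
\label{sec: pseudo}

Assume that $X$ is pseudo-proper. We take $W=H^0(X,L^2)$ and $W'=H^0(X,L^{q+1})$. Then all $G_e$ lie in $S$, and
\[I_m=\{(G,G')\in S\times S\mid F^{m*}\EE_G\cong\EE_{G'}\}.\]
In particular $I_0$ is an equivalence relation on $S$. We write $[G]$ for the class of $G$.

\begin{proposition}
\label{density}
Let $\Sigma\subseteq S$ be a constructible union of classes that contains every $G$ for which $\EE_G$ is periodic. Then $G_e\in\Sigma$ for infinitely many $e$.
\end{proposition}
\begin{proof}
Take $T$, $m$ and $C$ from Lemma \ref{recurrence}, and put $q=p^m$. Let $\Omega$ be an algebraically closed extension of $\kk$ of infinite transcendence degree. Global sections commute with extension of the ground field, so the descriptions of $S$, $I_0$ and $I_m$ remain valid for $\Omega$-points and bundles on $X_\Omega$. The set $\Sigma(\Omega)$ is again a union of classes.

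Let $(G,G')\in C(\Omega)$ be generic over $\kk$. The constructible set $I_m$ contains a dense subset of $C$, so $F^{m*}\EE_G\cong\EE_{G'}$. Both $G$ and $G'$ are generic points of $T$. It suffices to prove that $G\in\Sigma(\Omega)$, for then $\Sigma$ contains a nonempty open subset of $T$.

The class $[G]$ is the image, under the pairing in \eqref{Ge}, of the set of generating tuples in
\[H^0(X_\Omega,\EE_G\otimes L)^N\times H^0(X_\Omega,\EE_G^\vee\otimes L)^N.\]
This set is dense and constructible in a finite dimensional affine space. So $[G]$ is irreducible and constructible. Let $Z$ be the smallest closed set defined over $\kk$ that contains $[G]$; it is irreducible. An automorphism of $\Omega$ over $\kk$ takes $G$ to $G'$, so $Z$ is also the smallest such set containing $[G']$.

Choose $H\in[G]$ generic over the algebraic closure of $\kk(G)$. Then $H$ is a generic point of $Z$. Put $K_1=\kk(H)$. The matrix $H^{[q]}$ is defined over the subfield $K_1^p$, which contains $\kk$. Its image is therefore a vector bundle $V$ on $X_{K_1^p}$, and
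\[V_\Omega\cong F^{m*}\EE_H\cong\EE_{G'}.\]
Choose bases of $H^0(V\otimes L)$ and $H^0(V^\vee\otimes L)$ over $K_1^p$. The pairing then becomes a polynomial map $\Psi:\Aff^M\to\Mat_N(W)$ with coefficients in $K_1^p$. It sends the dense set of generating tuples onto $[G']$.

Let $\lambda\in\Omega^M$ be algebraically independent over $K_1$. Put $K_2=K_1(\lambda)$ and $H'=\Psi(\lambda^{[p]})$. Since $\lambda^{[p]}$ is also algebraically independent over $K_1$, the point $H'$ lies in $[G']$ and is a generic point of $Z$. Its coordinates lie in $K_2^p$. A transcendence basis $\mu$ of $K_2^p$ over $\kk(H')$ has $M$ elements. Hence
\[(H,\lambda)\mapsto(H',\mu)\]
defines a dominant rational self-map $\psi$ of $Z\times\Aff^M$ with $\psi^*K_2\subseteq K_2^p$.

We have $(H,H')\in I_m(\Omega)$. So for all $y$ in some dense open subset of $Z\times\Aff^M$, the projections of $y$ and $\psi(y)$ to $Z$ form a pair in $I_m$. A periodic orbit in this open set projects to matrices whose bundles are periodic. By Lemma \ref{periodic}, such matrices are dense in $Z$. They belong to $\Sigma$, which therefore contains a nonempty open subset of $Z$. Thus $H\in\Sigma(\Omega)$, and $G\in\Sigma(\Omega)$ because $[G]=[H]$.
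\end{proof}

\begin{theorem}
\label{thm: pseudo}
Let $f:Y\to X$ be a morphism of pseudo-proper varieties over an algebraically closed field of characteristic $p$. If $f$ induces the trivial homomorphism on \'etale fundamental groups, then $f^*E$ is trivial for every stratified bundle $E$ on $X$. In particular, every stratified bundle on a simply connected pseudo-proper variety is trivial.
\end{theorem}
\begin{proof}
Let $\Sigma$ be the set of $G\in S$ for which $f^*\EE_G$ is a trivial vector bundle. This condition says that $f^*G=ba$, for matrices of sizes $N\times r$ and $r\times N$ with entries in the finite dimensional space $H^0(Y,f^*L)$. So $\Sigma$ is a constructible union of classes.

If $\EE_G$ is periodic, then it is trivial on a connected finite \'etale cover of $X$ (Remark \ref{LS}). By hypothesis $f$ lifts to this cover, so $G\in\Sigma$. By Proposition \ref{density}, $f^*E_e$ is trivial for infinitely many $e$. The finite dimensional domain $H^0(Y,\OO_Y)$ equals $\kk$, and Lemma \ref{trivial}(1) applies.
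\end{proof}

\begin{remark}
\label{rmk: examples}
If $\Xb\setminus X$ has codimension at least two, then the direct image on $\Xb$ of a vector bundle on $X$ is coherent, so $X$ is pseudo-proper.

The complement of a negative definite configuration of curves on a smooth projective surface is also pseudo-proper, whether or not the configuration has a projective contraction. Indeed, it suffices to consider line bundles $A$ on the surface. If a section of $A$ over the complement has polar divisor $B$, then $(A+B)\cdot B\geq0$. This leaves finitely many $B$.

On the other hand, Totaro \cite{Totaro} constructed smooth curves of self-intersection zero, on surfaces over finite fields, no multiple of which moves. The complement of such a curve has no nonconstant functions, and by Riemann--Roch it is not pseudo-proper.
\end{remark}

\begin{corollary}
If $X$ is pseudo-proper and its \'etale fundamental group is finite, then every stratified bundle on $X$ has finite monodromy. This applies to the smooth locus of any globally $F$-regular integral projective scheme over $\kk$.
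\end{corollary}
\begin{proof}
The universal cover is pseudo-proper, since its vector bundles push forward to vector bundles. Apply Theorem \ref{thm: pseudo} to the covering map. In the globally $F$-regular case, connected covers that are \'etale in codimension one have bounded degree by \cite[Theorem D]{CST}.
\end{proof}

\section{Bundles of linear growth}
\label{sec: linear}

\begin{definition}
\label{defn: linear}
Let $E$ be a stratified bundle, and let $z$ be a column whose entries form a basis of $E_K$. We say that $E$ has \emph{linear growth} if for each boundary divisor $\Gamma$ there is a constant $c$ with the following property. For every $j\geq1$ and every differential operator $\theta$ on $\OO_\Gamma$ of order at most $j$, we have $\theta z=M_\theta z$ with $\pole_\Gamma(M_\theta)\leq cj$.
\end{definition}

The definition refers to the fixed compactification $\Xb$, and the results below hold for any choice of $\Xb$. The next lemma shows that the choice of $z$ does not matter.

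\begin{lemma}
\label{linear criterion}
The bundle $E$ has linear growth if and only if, for each boundary divisor $\Gamma$, there are bases $z_e$ of $E_{e,K}$ such that
\[z=M_ez_e^{p^e}\quad\text{with}\quad\pole_\Gamma(M_e^{\pm1})=O(p^e).\]
In particular, $h_*\OO_Y$ has linear growth for every finite \'etale cover $h:Y\to X$.
\end{lemma}
\begin{proof}
Suppose that the bases exist, and let $e$ be least with $p^e>j$. By \eqref{action}, $M_\theta=\theta(M_e)M_e^{-1}$. As $\theta$ is linear over $p^e$-th powers, this matrix has a pole of order $O(p^e)=O(j)$.

Conversely, choose coordinates \'etale at $\Gamma$. Let $z_e$ be a basis of the $\OO_\Gamma$-module generated by the components of $z$ at depth $e$. Then $M_e$ has no pole. The $p^e$-th powers of these components arise from $z$ by operators of order $<np^e$, so $\pole_\Gamma(M_e^{-1})\leq cnp^e$.

For $h_*\OO_Y$, write $z=Bz^p$ and take $z_e=z$. Then $M_e=BB^{[p]}\cdots B^{[p^{e-1}]}$.
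\end{proof}

\begin{theorem}
\label{thm: linear}
A variety $X$ over $\Fpb$ is simply connected if and only if every stratified bundle of linear growth on $X$ is trivial.
\end{theorem}
\begin{proof}
A connected cover $h:Y\to X$ of degree $>1$ gives the nontrivial bundle $h_*\OO_Y$, which has linear growth. Now assume that $X$ is simply connected and that $E$ has linear growth. We keep the notation of \S\ref{sec: families}, and measure poles along each boundary divisor $\Gamma$ with a local trivialization of $L$. Sections of a power of $L$ over $X$ whose poles along the boundary divisors are at most a given bound form a finite dimensional space.

We begin by bounding the matrices $G_e$. Fix $\Gamma$, and take $z_e$ and $M_e$ from Lemma \ref{linear criterion}. Write one of the fixed generators of $E\otimes L$ as $s=gz$, where $g$ is a row over $K$. Then $(1\otimes\phi)(s)=\phi(gM_e)z_e$. Since $\phi$ is defined on $X'$,
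\[\pole_\Gamma(\phi(gM_e))\leq\lceil\pole_\Gamma(gM_e)/p^e\rceil=O(1).\]
So the coordinates of the $s_{e,j}$ in the basis $z_e$ have poles bounded independently of $e$. The same holds for the $t_{e,i}$ in the dual basis. Hence all $G_e$ lie in $\Mat_N(W)$ for one finite dimensional $W$.

Take $T$, $m$ and $C$ from Lemma \ref{recurrence}, and put $q=p^m$. We have $z_e=M'z_{e+m}^q$ with $(M')^{[p^e]}=M_e^{-1}M_{e+m}$. So $M'$ and its inverse have poles bounded independently of $e$. The same is then true of
\[u=\big(\langle t_{e,i},s_{e+m,j}^q\rangle\big)\quad\text{and}\quad v=\big(\langle t_{e+m,i}^q,s_{e,j}\rangle\big).\]
We can therefore choose a finite dimensional $W'$ such that $(G_{e+m},G_e)\in I_m$ for all $e$. Then $I_m$ contains a nonempty open subset of $C$.

By a \emph{cycle} we mean a sequence $(H_i)_{i\in\mathbb{Z}/l}$ with $(H_i,H_{i+1})\in I_m$ for all $i$. In some linear coordinates, $T$ and $I_m$ are defined over a finite field. Apply Remark \ref{Hrushovski} to nonempty open subsets of $C$ contained in $I_m$. We find in every nonempty open subset of $T$ a point $H$ with $(H,\sigma H)\in I_m$, where $\sigma$ is a power of the Frobenius of that field. The sequence $(\sigma^iH)$ is a cycle. So the members of cycles are dense in $T$.

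{\it Claim.} There is a constant $c_1$ such that every member of every cycle has the form $ba$, where $b$ and $a$ are matrices of sizes $N\times r$ and $r\times N$ over $H^0(X,L)$ with poles of order at most $c_1$ along the boundary divisors.

Let $(H_i)$ be a cycle of length $l$. Choose $u_i,v_i\in\Mat_N(W')$ as in Lemma \ref{block}. They define isomorphisms $F^{m*}\EE_{H_i}\cong\EE_{H_{i+1}}$, whose composite is an isomorphism $F^{ml*}\EE_{H_0}\cong\EE_{H_0}$. As $X$ is simply connected, $\EE_{H_0}$ has a basis fixed by it (Remark \ref{LS}). Carry this basis around the cycle. We obtain factorizations
\[H_i=b_ia_i,\qquad u_i=b_{i+1}a_i^{[q]},\qquad v_i=b_i^{[q]}a_{i+1}.\]
Choose an $r\times r$ submatrix $g=b'a'$ of $H_{i+1}$ with nonzero determinant, where $b'$ consists of rows of $b_{i+1}$ and $a'$ of columns of $a_{i+1}$. Let $u'$ and $v'$ consist of the corresponding rows of $u_i$ and columns of $v_i$. Then
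\[a_i^{[q]}=a'g^{-1}u',\qquad b_i^{[q]}=v'g^{-1}b'.\]
The entries of $g$, $u'$ and $v'$, as well as $\det g$, lie in fixed finite dimensional spaces, and $v_\Gamma$ takes finitely many values on such a space. Hence $g^{-1}u'$ and $v'g^{-1}$ have poles of order at most some $c_1$ independent of the cycle. If $\alpha=\max_i\pole_\Gamma(a_i)$, then $q\alpha\leq\alpha+c_1$, so $\alpha\leq c_1$. The same argument applies to the $b_i$, and the Claim follows.

The products $ba$ in the Claim form a constructible set that contains a dense subset of $T$. It therefore contains a nonempty open subset of $T$, and hence $G_e$ for infinitely many $e$. For these $e$ the vector bundle $E_e$ is trivial. By Lemma \ref{trivial}, $E$ is trivial.
\end{proof}

\section{Holonomic bundles with infinite monodromy}

We end by showing that the conclusion of Theorem \ref{thm: finite field}(1) characterizes the varieties without nonconstant functions.

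\begin{example}
\label{ex: infinite}
Let $\kk$ be finite and let $g\in H^0(X,\OO_X)$ be nonconstant. After extracting $p$-th roots, we may assume that $g\notin K^p$. For $\varepsilon\in\{0,1\}^{\mathbb{N}}$, define a stratified bundle $E^\varepsilon$ by
\[E^\varepsilon_e=\OO_Xu_e\oplus\OO_Xw_e,\qquad u_e=u_{e+1}^p,\qquad w_e=w_{e+1}^p+\varepsilon_e\,g\,u_{e+1}^p.\]
Each $E^\varepsilon$ is holonomic by Lemma \ref{sufficient}.

{\it Claim.} For all but countably many $\varepsilon$, the bundle $E^\varepsilon$ does not have finite monodromy.

\begin{proof}
Choose coordinates with $\partial_1g\neq0$. By \eqref{action},
\[\partial_1^{[p^e]}w_0=\Big(\varepsilon_e(\partial_1g)^{p^e}+\sum_{i<e}\varepsilon_i\,\partial_1^{[p^e]}(g^{p^i})\Big)u_0.\]
So distinct sequences give distinct $D_X$-module structures on $\OO_X^2$. As $K$ is countable, each isomorphism class contains only countably many of them. A bundle of rank two with finite monodromy is a subbundle of $(h_*\OO_Y)^2$ for one of countably many covers $h$, and a subbundle is determined by its generic stalk. Hence such bundles form countably many isomorphism classes.
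\end{proof}
\end{example}

\begin{thebibliography}{CST18}

\bibitem[And00]{Anderson} G.~W. Anderson, \emph{An elementary approach to $L$-functions mod $p$}, J. Number Theory \textbf{80} (2000), 291--303.

\bibitem[Bav09]{Bavula} V.~V. Bavula, \emph{Dimension, multiplicity, holonomic modules, and an analogue of the inequality of Bernstein for rings of differential operators in prime characteristic}, Represent. Theory \textbf{13} (2009), 182--227.

\bibitem[B\"og02]{Bogvad} R.~B\"ogvad, \emph{An analogue of holonomic $D$-modules on smooth varieties in positive characteristics}, Homology Homotopy Appl. \textbf{4} (2002), no.~2, 83--116.

\bibitem[BV15]{BV} N.~Borne and A.~Vistoli, \emph{The Nori fundamental gerbe of a fibered category}, J. Algebraic Geom. \textbf{24} (2015), 311--353.

\bibitem[CST18]{CST} J.~Carvajal-Rojas, K.~Schwede, and K.~Tucker, \emph{Fundamental groups of $F$-regular singularities via $F$-signature}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018), 993--1016.

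\bibitem[Chr79]{Christol} G.~Christol, \emph{Ensembles presque p\'eriodiques $k$-reconnaissables}, Theoret. Comput. Sci. \textbf{9} (1979), 141--145.

\bibitem[EM10]{EM} H.~Esnault and V.~Mehta, \emph{Simply connected projective manifolds in characteristic $p>0$ have no nontrivial stratified bundles}, Invent. Math. \textbf{181} (2010), 449--465.

\bibitem[ES16]{ES} H.~Esnault and V.~Srinivas, \emph{Simply connected varieties in characteristic $p>0$}, with an appendix by J.-B. Bost, Compos. Math. \textbf{152} (2016), 255--287.

\bibitem[ES19]{ES2} H.~Esnault and V.~Srinivas, \emph{A relative version of Gieseker's problem on stratifications in characteristic $p>0$}, Int. Math. Res. Not. (2019), arXiv:1705.06249.

\bibitem[Fak03]{Fakhruddin} N.~Fakhruddin, \emph{Questions on self maps of algebraic varieties}, J. Ramanujan Math. Soc. \textbf{18} (2003), 109--122.

\bibitem[Gie75]{Gieseker} D.~Gieseker, \emph{Flat vector bundles and the fundamental group in non-zero characteristics}, Ann. Scuola Norm. Sup. Pisa (4) \textbf{2} (1975), 1--31.

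\bibitem[Kah06]{Kahn} B.~Kahn, \emph{Sur le groupe des classes d'un sch\'ema arithm\'etique}, Bull. Soc. Math. France \textbf{134} (2006), 395--415.

\bibitem[Kat73]{Katz} N.~M. Katz, \emph{$p$-adic properties of modular schemes and modular forms}, Lecture Notes in Math. \textbf{350}, Springer, 1973, 69--190.

\bibitem[LS77]{LS} H.~Lange and U.~Stuhler, \emph{Vektorb\"undel auf Kurven und Darstellungen der algebraischen Fundamentalgruppe}, Math. Z. \textbf{156} (1977), 73--83.

\bibitem[LZ25]{LZ} A.~Langer and L.~Zhang, \emph{$F$-divided bundles on normal $F$-finite schemes}, arXiv:2510.10582.

\bibitem[Lyu11]{Lyubeznik} G.~Lyubeznik, \emph{A characteristic-free proof of a basic result on $D$-modules}, J. Pure Appl. Algebra \textbf{215} (2011), 2019--2023.

\bibitem[Tot09]{Totaro} B.~Totaro, \emph{Moving codimension-one subvarieties over finite fields}, Amer. J. Math. \textbf{131} (2009), 1815--1845.

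\bibitem[Var18]{Varshavsky} Y.~Varshavsky, \emph{Intersection of a correspondence with a graph of Frobenius}, J. Algebraic Geom. \textbf{27} (2018), 1--20.

\bibitem[Zha26]{Zhang} W.~Zhang, \emph{Keller maps and holonomic $D$-modules}, arXiv:2609.10180.

\end{thebibliography}

\end{document}
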